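# TOPOLOGICAL JACOBI FORMS ARE SU-BORDISM MODULO FLOPS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We build connective topological Jacobi forms from SU-manifolds and flops: tjF is an MSU-module Thom spectrum over the Stiefel manifold $U/U(5)$, and the topological elliptic genus is its bottom cell. We also prove a Conner–Floyd theorem: the TJF-homology of any space is obtained from its SU-bordism by dividing out flops and extending scalars. No primes are inverted.

## 1. Introduction

Bauer and Meier [BM25] constructed the $E_\infty$-ring TJF of *topological Jacobi forms* from the universal spectral elliptic curve, together with a connective version tjF. Lin and Yamashita [LY24] refined the two-variable elliptic genus of SU-manifolds to a map $\mathrm{Jac}\colon \mathrm{MSU}\to\mathrm{TJF}$. Bauer and Yamashita [BY26] lifted it to
$$\mathrm{jac}\colon \mathrm{MSU}\to\mathrm{tjF}$$
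and proved that the lift is onto in homotopy.

One would like to describe these theories in terms of manifolds. Totaro [Tot00] proposed that elliptic homology is bordism modulo flops. An *SU-flop* is a certain twisted $\mathbb{CP}^3$-bundle, recalled in Section 4. Totaro proved that SU-flops generate the kernel of the elliptic genus on $\mathrm{MSU}_*[\frac12]$, and he used the Sullivan–Baas construction to obtain a homology theory with coefficients $\mathbb Z[\frac12][b_2,b_3,b_4]$. The problem of finding an integral version is raised in [BY26, Sections 1 and 8]. We solve it on the level of homology theories. Our first result is:

**Theorem 1.1.** *There is a class $f\in\widetilde{\mathrm{MSU}}{}^0(\mathbb{CP}^\infty/\mathbb{CP}^4)$, represented by SU-flops, with the following property. The unit $1+f$ defines an MSU-line bundle over the infinite Stiefel manifold $U/U(5)$, and its Thom spectrum $T$ admits an equivalence*
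$$T\simeq \mathrm{tjF}$$
*under which the bottom cell $\mathrm{MSU}\to T$ becomes* jac.

In particular, tjF is an MSU-module. The definition of $T$ involves neither elliptic curves nor tmf. Its MSU-cells are those of a Sullivan–Baas theory with one singularity type in each dimension $10,12,14,\dots$. The types come in pairs attached to each other by $\eta$, and the Stiefel manifold keeps track of this.

Totaro's characterization of flop-invariant Chern numbers now extends to genera with values in ring spectra.

**Corollary 1.2.** *Let $\varphi\colon\mathrm{MSU}\to E$ be a map of $E_\infty$-rings. Then $\varphi$ is flop invariant, in the sense that $\varphi\circ\mathrm{flop}\simeq0$ for the map (4.1), if and only if $\varphi$ factors through* jac. *In that case the factorization can be chosen MSU-linear, and $E\otimes_{\mathrm{MSU}}\mathrm{tjF}\simeq E\otimes (U/U(5))_+$.*

For the periodic theory there is a description that involves no choices. Let $I_*(X)\subset\mathrm{MSU}_*(X)$ be the subgroup of SU-flops over $X$. Our second main result is:

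**Theorem 1.3.** *For every space or spectrum $X$, the topological elliptic genus induces an isomorphism*
$$\big(\mathrm{MSU}_*(X)/I_*(X)\big)\otimes_{\mathrm{MSU}_*}\pi_*\mathrm{TJF}\ \xrightarrow{\ \cong\ }\ \mathrm{TJF}_*(X).$$
*More concretely, let $I'_*(X)$ be generated by $I_*(X)$ and all products $M\times Z$, where $Z\in\mathrm{MSU}_*(X)$ and $M$ is a closed SU-manifold of dimension divisible by 8 whose classical elliptic genus vanishes. If $\Delta\in\mathrm{MSU}_{24}$ has the discriminant as its elliptic genus, then*
$$\big(\mathrm{MSU}_*(X)/I'_*(X)\big)[\Delta^{-1}]\cong\mathrm{TJF}_*(X).$$

Thus every TJF-homology class of a space, torsion or not, is represented by a closed SU-manifold after multiplication by a power of $\Delta$. All relations among these manifolds are explicit.

*Remark 1.4.* Neither step in Theorem 1.3 can be omitted, and the Thom spectrum in Theorem 1.1 cannot be replaced by an ordinary quotient of MSU. See Section 8. ⌟

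Theorem 1.3 is modeled on the theorems of Conner–Floyd [CF66b] and Hopkins–Hovey [HH92] for $K$-theory, and of Kreck–Stolz [KS93] for the Ochanine genus. Ochanine [Och87] showed that the unmodified Conner–Floyd theorem fails for $\mathrm{MSU}\to\mathrm{KO}$. Borisov and Libgober [BL06] described the rational SU-bordism of classifying spaces modulo flops. Bakuradze [Bak23] studied $c_1$-spherical bordism modulo flops with 2 inverted. The idea of writing a regular quotient as a Thom spectrum over a unitary group is taken from Basu–Sagave–Schlichtkrull [BSS20], who work over even ring spectra.

The main difficulty in Theorem 1.1 is to map $T$ to tjF, on which [BY26] provides no multiplication. We map $T$ to the Tate construction of tmf instead. The obstruction to lifting this map is a residue in $\mathrm{tmf}^2(T)$, which we show to vanish by Anderson duality.

Section 2 collects the facts we use about tjF and tmf, and Section 3 those about MSU and its modules. In Section 4 we find enough flops at the prime 2. Section 5 constructs $T$, and Section 6 proves Theorem 1.1 and Corollary 1.2. Theorem 1.3 is proved in Section 7, and Section 8 justifies Remark 1.4.

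Throughout, $R=\mathrm{MSU}$, the smash product is written $\otimes$, and $X/\eta=X\otimes C\eta$. A graded group is *even* if it vanishes in odd degrees.

## 2. Topological Jacobi forms and elliptic genera

We have $\mathrm{tjF}=\mathrm{tmf}\otimes P_\infty$ and $\mathrm{TJF}=\mathrm{TMF}\otimes P_\infty$, where $P_\infty$ has one cell in each dimension $0,4,6,8,\dots$.

**Fact 2.1** ([BM25, Theorem 1.9], [BY26, Corollary 5.8]). *The group $\pi_*\mathrm{tjF}$ is a finitely generated subring of $\pi_*\mathrm{TJF}=\pi_*\mathrm{tjF}[\Delta^{-1}]$, with rationalization $\mathbb Q[b_2,b_3,b_4]$, where $|b_i|=2i$. It contains classes $x_i$ of degree $2i$ for $i=3,4,8$ such that*

1. *its torsion subgroup is $\mathbb F_2[x_4,x_8]\{\eta,\eta^2\}$;*
2. *$\Delta\equiv x_4x_8$ modulo $(2,x_3)$.*

**Fact 2.2** ([BY26, Theorems 1.1, 1.2, 3.6]). *The map* Jac *is a homotopy ring map that refines the classical elliptic genus. Its lift* jac *is surjective on homotopy groups.*

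Let $L=\mathrm{tmf}^{tS^1}=\operatorname{colim}_m\mathrm{tmf}^{\mathbb{CP}^\infty_{-m}}$ and $\bar L=\operatorname{colim}_m\mathrm{tmf}^{\mathbb{CP}^0_{-m}}$. Restriction gives a map $L\to\bar L$.

**Fact 2.3** ([AFG08], [CL25, Corollary 5.18], [BY26, Sections 3.4 and 4]). *The Jacobi orientation is an $E_\infty$-map $\sigma^\sharp\colon R\to L$. Its composite with $L\to(\mathrm{tmf}_{\mathbb Q})^{tS^1}$ gives the Laurent expansion at $z=0$ of the classical elliptic genus. There is a fiber sequence*
$$\mathrm{tjF}\to\bar L\xrightarrow{\mathrm{res}}\Sigma^2\mathrm{tmf},$$
*and the two maps $R\to\bar L$ induced by $\sigma^\sharp$ and* jac *agree.*

We use the last assertion only rationally. Note that $\mathrm{tjF}\to\bar L$ is injective on rational homotopy, since $\pi_*\mathrm{tmf}\otimes\mathbb Q$ and $\pi_*\mathrm{tjF}\otimes\mathbb Q$ are even.

**Fact 2.4.**

1. ([DFHH14], [Mat16]) *The cofiber of $\mathrm{tmf}\to\mathrm{Tmf}$ has homotopy only in degrees $\le-21$. The spectrum* Tmf *is the pullback of $\mathcal O_1=\mathrm{tmf}[c_4^{-1}]$ and $\mathcal O_2=\mathrm{TMF}$ over $\mathcal O_{12}=\mathrm{TMF}[c_4^{-1}]$. Each $\mathcal O$ of these three is $E(2)$-local at every prime, and $\mathrm{MU}_*\mathcal O$ is even and flat over $\mathrm{MU}_*$. The ring $\mathrm{MU}_*\mathrm{tmf}$ is polynomial.*
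2. ([Sto12], [BR21, Chapter 10]) *The Anderson dual of* Tmf *is $\Sigma^{21}\mathrm{Tmf}$.*
3. ([Hop14]) *At the prime 2, $L_{K(1)}\mathrm{tmf}\simeq \mathrm{KO}[j^{-1}]^\wedge_2$ as spectra. Thus $(\mathrm{tmf}/2)[v_1^{-1}]$ is a sum of copies of $\mathrm{KO}/2$.*
4. ([Mat16]) *There is a finite spectrum $Y_0$ with even cells, starting in dimension 0, such that $\pi_*(\mathrm{tmf}\otimes Y_0)$ is even and torsion-free.*

For (4), take the smash product of integral forms of the complexes that convert tmf to $\mathrm{tmf}_1(3)$ at 2 and to $\mathrm{tmf}_1(2)$ at 3.

## 3. Modules over MSU

### 3.1. Review of $\mathrm{MSU}_*$

For any spectrum $X$ there is an exact sequence
$$\pi_{n-1}X\xrightarrow{\eta}\pi_nX\xrightarrow{q}\pi_n(X/\eta)\xrightarrow{\delta}\pi_{n-2}X\xrightarrow{\eta}\pi_{n-1}X .$$
Put $\partial=q\delta$, and let $\mathcal H_*(X)$ be the homology of $(\pi_*(X/\eta),\partial)$.

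The spectrum $R/\eta$ represents $c_1$-spherical bordism; write $W_*=\pi_*(R/\eta)$. Let $s_n$ be the Milnor number. Set $m_n=p$ if $n+1$ is a power of a prime $p$, and $m_n=1$ otherwise.

**Fact 3.1** ([CF66a], [Sto68, Chapter X], [CLP19]).

1. *The group $W_*$ embeds in $\mathrm{MU}_*$. For a twisted product extending the $R_*$-module structure, it is a polynomial ring $\mathbb Z[\rho_1,\rho_3,\rho_4,\dots]$ with $|\rho_n|=2n$ and $\rho_1=[\mathbb{CP}^1]$. For $n\geq3$, the number $s_n$ vanishes on decomposables, and generators are characterized by $s_n(\rho_n)=\pm m_nm_{n-1}$.*
2. *We have $\partial\rho_1=2$ and $\partial(ab)=a\,\partial b+b\,\partial a-\rho_1\,\partial a\,\partial b$. The generators can be chosen with $\partial\rho_{2k}=\rho_{2k-1}$ for $k\ge2$. For any such choice,*
$$\mathcal H_*(R)=\mathbb F_2[\rho_1^2,\omega_2,\omega_3,\dots],\qquad \omega_k=\rho_{2k}^2-\rho_1\rho_{2k-1}\rho_{2k}.$$
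3. *$\pi_nR=0$ for $n\equiv3,5,7\pmod 8$. The ring $R_*[\frac12]$ is polynomial on one generator in each degree $2n\ge4$, with $s_n=\pm m_nm_{n-1}$ up to a power of 2.*

In particular $\eta^3=0$ in $R_*$, so an $R$-module $N$ with $N/\eta=0$ is zero.

There are classes $\tilde x_3\in R_6$ and $\tilde x_4\in R_8$ with images $\pm\rho_3$ and $\rho_1^4$ in $W_*$ and with $\mathrm{jac}(\tilde x_i)=x_i$ [BY26, Corollary 6.7]. We have $\eta\tilde x_3=0$, since $R_7=0$. Their Hurewicz images in $\mathrm{MU}_*R_{(2)}$ satisfy
$$\tilde x_3\equiv v_2\bmod(2,v_1),\qquad \tilde x_4\equiv v_1^4\bmod 2.\tag{3.2}$$
Indeed, these congruences hold in $\mathrm{MU}_{(2)*}$, because $s_3(\rho_3)=\pm6$ and the twisted product agrees with the usual one modulo 2. They are invariant under the right unit, and $\mathrm{MU}_*R$ is an $\mathrm{MU}_*$-module summand of $\mathrm{MU}_*\mathrm{MU}$.

**Lemma 3.3.** *Let $Y$ be a spectrum of finite type with even cells, starting in dimension 0, and let $N$ be an $R$-module up to homotopy. Then $N/\eta$ is a natural retract of $N/\eta\otimes Y$. In particular, $\pi_*(N/\eta)$ is a natural retract of $\mathrm{MU}_*N\oplus\mathrm{MU}_{*-2}N$.*

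*Proof.* Since $W_*$ is even, all maps from odd suspensions of $C\eta$ to $R/\eta$ are null. So the unit $C\eta\to R\otimes C\eta$ extends over $C\eta\otimes Y$, one cell of $Y$ at a time. The retraction is $N\otimes C\eta\otimes Y\to N\otimes R\otimes C\eta\to N\otimes C\eta$. For the last assertion take $Y=\mathrm{MU}$. □

The following sequence is due to Conner and Floyd for $N=R$.

**Lemma 3.4.** *Let $N$ be an $R$-module with $\pi_*(N/\eta)$ even. For even $n$ there is a natural exact sequence*
$$0\to\pi_{n+1}N\to\mathcal H_n(N)\to\pi_{n-3}N\to0 .$$

*Proof.* By evenness, multiplication by $\eta$ is onto each odd homotopy group of $N$ and injective on each odd homotopy group.

The first map sends $\eta x$ to $[qx]$. It is well defined because $\eta x=0$ implies $x=\delta y$. If $qx=q\delta y$, then $x-\delta y$ is a multiple of $\eta$ in even degree, hence a multiple of $\eta^2$. So $\eta x=0$, and the map is injective.

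For a cycle $c$ we have $\delta c=\eta w$ for a unique $w\in\pi_{n-3}N$, and the second map sends $[c]$ to $w$. Its kernel consists of the classes $[qx]$. It is onto because every $w\in\pi_{n-3}N$ is a multiple of $\eta$, so that $\eta^2w=0$ and $\eta w$ lies in the image of $\delta$. □

### 3.2. Spectra of real type

If $\pi_*(E/\eta)$ is even and torsion-free, then the torsion subgroup of $\pi_*E$ is $\eta\pi_*E$. It is killed by 2 and contains all elements of odd degree.

**Definition 3.5.** A spectrum $E$ is *of real type* if $\pi_*(E/\eta)$ is even and torsion-free and $\pi_nE=0$ for $n\equiv3,5,7\pmod8$.

Such a spectrum has torsion only in degrees $1,2$ modulo 8. Examples are $R$, ko and KO.

The spectrum tjF is also of real type. By Fact 2.1, only the torsion-freeness of $\pi_*(\mathrm{tjF}/\eta)$ needs proof. A torsion class $t$ dies in $\pi_*(\mathrm{TJF}/\eta)$, which is torsion-free by Lemma 3.3. Since $\pi_*\mathrm{tjF}$ injects into $\pi_*\mathrm{TJF}$, we get $\delta t=0$. Hence $t=qx$ with $x$ torsion. Then $x$ is a multiple of $\eta$, and $t=0$.

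**Lemma 3.6.** *Let $E$ be of real type. Let $Y$ be bounded below and of finite type, with even cells. Suppose that the cohomology of $(H^*(Y;\mathbb F_2),\mathrm{Sq}^2)$ lies in degrees congruent to $d$ modulo 8.*

1. *$\pi_n(E\otimes Y)=0$ for odd $n\not\equiv d+1\pmod 8$.*
2. *If $d\not\equiv2\pmod8$, then a map $Y\to E$ that is zero on rational homotopy is null.*

*Proof.* Choose cells for $Y$ whose mod 2 classes are adapted to the splitting of the dual of $\mathrm{Sq}^2$ into boundaries, homology, and a complement to the cycles. Let $Y_p$ be the union of the $(p-2)$-skeleton and the $p$-cells in that complement. Then $Y_{p+2}/Y_p$ is a sum of copies of $\Sigma^pC\eta$ and, if $p\equiv d$, of $S^p$. This proves (1).

If $d\not\equiv 2$, then $E^1$ vanishes on these quotients. So $E^1(Y_p)=0$ and the restriction maps on $E^0$ are onto, whence $E^1(Y)=0$. It follows that $E^0(Y)$ injects into $(E/\eta)^0(Y)$. The Atiyah–Hirzebruch spectral sequence for the latter collapses and is torsion-free, so its elements are detected rationally. □

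For $Y=R$ we have $d=0$. Indeed, $\mathrm{Sq}^2$ kills the Thom class and $\mathrm{Sq}^2c_{2i}=c_{2i+1}$, so the cohomology is $\mathbb F_2[c_2^2,c_4^2,\dots]$.

### 3.3. Passage to KO-modules

**Lemma 3.7.** *The $R_*$-module $R_*\mathrm{KO}$ is a filtered colimit of free modules on generators of even degree. In particular it is flat, and $\pi_*(\mathrm{KO}\otimes N)=R_*\mathrm{KO}\otimes_{R_*}\pi_*N$ for every $R$-module $N$.*

*Proof.* We have $\mathrm{KO}=\operatorname{colim}_n\Sigma^{-8n-4}\Sigma^\infty B\mathrm{Sp}$. The cells of $B\mathrm{Sp}$ have dimensions divisible by 4 and $\pi_{4j-1}R=0$, so $R\otimes B\mathrm{Sp}$ is a free $R$-module. □

The next lemma is a variant of Bousfield's freeness criterion in united $K$-theory [Bou90].

**Lemma 3.8.** *Let $N'\to N$ be a map of KO-modules that is onto on $\pi_*$ and on $\pi_*(-/\eta)$. Suppose $N$ is of real type with countable homotopy groups. Then $N'_*(X)\to N_*(X)$ is onto for every spectrum $X$.*

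*Proof.* Any module map to $N$ from a finite sum of copies of KO, $\Sigma^2\mathrm{KO}$ and $\mathrm{KU}=\mathrm{KO}/\eta$ lifts to $N'$. So it suffices to write $N$ as a sequential colimit of such sums.

Let $M=\pi_0(N/\eta)$, with the involution $\psi$ given by complex conjugation. Then $\pi_*(N/\eta)=M[u^{\pm1}]$ and $\partial(mu^j)=\pm(m-(-1)^j\psi m)u^{j-1}$. As $\pi_{-2}N$ and $\pi_0N$ are torsion-free, every cycle of degree 0 or 2 is killed by $\delta$. Hence $\pi_0N$ is the group of invariants of $\psi$, and $\pi_2N$ maps onto the anti-invariants with kernel $\eta^2\pi_0N$.

Write $M$ as an increasing union of finitely generated $\psi$-stable subgroups $M_i$. Each is a sum of trivial, sign and regular representations [Rei57]. By the preceding paragraph, $M_i\subset M$ is induced by a map $N_i\to N$, where $N_i$ is the corresponding sum of copies of KO, $\Sigma^2\mathrm{KO}$ and KU.

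For large $j$, the map $N_i\to N$ factors through $N_j$. On the summands KO and KU this holds because maps to $N$ are determined by elements of $M$. On a summand $\Sigma^2\mathrm{KO}$ it holds up to an element of $\eta^2\pi_0N$, and that element comes from $N_j$ for large $j$. After passing to a subsequence we get a map $\operatorname{colim}N_i\to N$. It is an equivalence modulo $\eta$, hence an equivalence. □

## 4. SU-flops

Let $Z$ be a closed manifold with complex vector bundles $A,B$ of rank 2 and an SU-structure on the stable bundle $TZ\oplus A\oplus B$. The associated *SU-flop* [Tot00] is the manifold $\mathbb{CP}(A\oplus B^*)$ with stable tangent bundle
$$TZ\ \oplus\ A\otimes\mathcal O(1)\ \oplus\ B\otimes\mathcal O(-1).$$
As in [BY26, Definition 8.4], this construction is an $R$-module map
$$\mathrm{flop}\colon F=R\otimes\Sigma^6\mathrm{MU}(2)\otimes\mathrm{MU}(2)\longrightarrow R,\tag{4.1}$$
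where $\mathrm{MU}(2)$ has its bottom cell in dimension 0. The group $I_*(X)$ is the image of $F_*(X)\to R_*(X)$. By [Tot00, Theorem 6.1], the classical elliptic genus maps $R_*[\frac12]$ onto $\mathbb Z[\frac12][b_2,b_3,b_4]$, with kernel the image of $\pi_*F[\frac12]$.

We have $H^*(\mathrm{MU}(2);\mathbb F_2)=\Sigma^{-4}c_2\mathbb F_2[c_1,c_2]$ and $\mathrm{Sq}^2(c_1^ac_2^b)=(a+b)c_1^{a+1}c_2^b$. So its $\mathrm{Sq}^2$-cohomology lies in degrees $4$ modulo 8. By the Künneth formula, Lemma 3.6 applies to $F$ with $d=6$. This gives:

**Proposition 4.2.** *The composite $\mathrm{jac}\circ\mathrm{flop}\colon F\to\mathrm{tjF}$ is null.* □

The group $\pi_*(F/\eta)$ has the same description as $\pi_*F$, with a $c_1$-spherical structure in place of the SU-structure.

**Proposition 4.3.** *For each $k\ge3$, the image of $\pi_{4k}(F/\eta)\to W_{4k}$ contains a class $\rho_{2k}$ such that $\rho_{2k}$ and $\rho_{2k-1}:=\partial\rho_{2k}$ are both polynomial generators of $W_*$.*

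*Proof.* For $w\in W_{4k}$, consider the integers
$$a(w)=\frac{s_{2k}(w)}{m_{2k}m_{2k-1}},\qquad b(w)=\frac{s_{2k-1}(\partial w)}{m_{2k-1}m_{2k-2}}.$$
By Fact 3.1(2), the boundary of a decomposable class is, modulo decomposables, an even multiple of a generator. Hence $a(w)\equiv b(w)\pmod 2$.

Let $\Lambda\subset\mathbb Z^2$ be the group of pairs $(a(w),b(w))$ with $w$ in the image of $\pi_{4k}(F/\eta)$. We must show that $(1,1)\in\Lambda$, and we can do so one prime at a time. If $v$ is an SU-flop of dimension $4k-2$, then $\rho_1v$ lies in this image and contributes
$$\big(0,\ 2s_{2k-1}(v)/m_{2k-1}m_{2k-2}\big).\tag{4.4}$$

By Totaro's theorem, every polynomial generator of $R_*[\frac12]$ of degree at least 10 is congruent to a flop modulo decomposables. Using degree $4k$, and degree $4k-2$ in (4.4), we get $\Lambda[\frac12]=\mathbb Z[\frac12]^2$.

At the prime 2 it suffices to find one $w$ in the image with $a(w)$ odd. For then $b(w)$ is odd, and (4.4) with $v=\delta w$ gives $(0,2b(w))\in\Lambda$.

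Put $n=2k$. Let $t_1,\dots,t_4$ be the negatives of the Chern roots of $A\oplus B^*$, and let $h_r$ denote the complete symmetric polynomial of degree $r$. Since $n$ is even, conjugating a summand of the tangent bundle does not affect $s_n$. Integration along the fiber gives, as in [Tot00],
$$s_n\big(\mathbb{CP}(A\oplus B^*)\big)=\pm\int_ZS_n,\qquad S_n=\sum_{i=1}^4h_{n-3}(t_j-t_i:\ j\ne i).$$
Since $W_*$ is even, the Atiyah–Hirzebruch spectral sequence for $\pi_*(F/\eta)$ collapses. Thus every integral homology class of $BU(2)\times BU(2)$ is the fundamental class of some $(Z,A,B)$. It follows that every coefficient of $S_n$ is a Milnor number of a class in the image.

The coefficient of $t_1^{n-3-i}t_2^i$, for $0\le i\le n-3$, is
$$e_i=2+(-1)^i\left(\binom{n-1}{i}-\binom{n-1}{i+2}\right)\equiv\binom n{i+1}+\binom n{i+2}\pmod2 .$$
If all $e_i$ are even, then $\binom n1,\dots,\binom n{n-1}$ are all even, so $n$ is a power of 2. In that case $n\geq8$, and $e_0=3-\binom{n-1}2\equiv2\pmod4$. Now $m_nm_{n-1}$ is odd unless $n$ is a power of 2, when it is twice an odd number. So in both cases some $e_i/m_nm_{n-1}$ is odd. □

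From now on the generators $\rho_n$ for $n\ge5$ are those of Proposition 4.3. We write
$$\mathfrak a=(\rho_5,\rho_6,\dots)\subset W_* .$$

## 5. The Thom spectrum

### 5.1. Construction

Let $P=\mathbb{CP}^\infty/\mathbb{CP}^4$. It is filtered with quotients $\mathbb{CP}^{2k}/\mathbb{CP}^{2k-2}\simeq\Sigma^{4k-2}C\eta$. As $W_*$ is even, this filtration splits after tensoring with $R$:
$$R\otimes P\simeq\bigoplus_{k\ge3}R\otimes\Sigma^{4k-2}C\eta .$$
By the self-duality of $C\eta$, the $R$-module maps from $R\otimes P$ to a module $N$ form the group $\prod_{k\geq3}\pi_{4k}(N/\eta)$. The classes $\rho_{2k}$ therefore define a map
$$f\colon R\otimes P\to F\xrightarrow{\mathrm{flop}}R,$$
which we also regard as a class in $\widetilde R^0(P)$.

The unit $1+f\colon P\to GL_1R$ is adjoint to a map of spectra $\Sigma^\infty P\to gl_1R$. Let $V=U/U(5)$. By Miller's splitting [Mil85], the standard inclusion $\Sigma P\to V$ has a stable retraction.

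**Definition 5.1.** Let $\xi\colon V\to BGL_1R$ be adjoint to
$$\Sigma^\infty V\to\Sigma^\infty\Sigma P\to\Sigma\, gl_1R.$$
Let $T$ be its $R$-module Thom spectrum [ABGHR14], and let $\iota\colon R\to T$ be the bottom cell.

The Thom spectrum of $\xi|_{\Sigma P}$ is the cofiber of $f$. Hence $\iota\circ f$ is null.

**Lemma 5.2.** *Let $\varphi\colon R\to E$ be an $E_\infty$-map with $\varphi\circ f$ null. Then $E\otimes_RT\simeq E\otimes V_+$, and $\varphi$ extends to an $R$-module map $T\to E$.*

*Proof.* The composite $\Sigma^\infty P\to gl_1R\to gl_1E$ is null, so $\xi$ becomes trivial in $BGL_1E$. Apply the Thom isomorphism, and then collapse $V$ to a point. □

### 5.2. The homotopy of $T$

**Proposition 5.3.** *The map $\mathrm{MU}_*R\to\mathrm{MU}_*T$ is onto, with kernel the image of $\mathrm{MU}_*(R\otimes P)$. This ideal is generated by classes $u_5,u_6,\dots$, with $|u_n|=2n$, that belong to a system of polynomial generators of $\mathrm{MU}_*R$ over $\mathbb Z$.*

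*Proof.* Choose an $\mathrm{MU}_*R$-basis $\beta_5,\beta_6,\dots$ of $\mathrm{MU}_*(R\otimes P)$ coming from bases of $\mathrm{MU}_*(\Sigma^{4k-2}C\eta)$. Put $u_n=f_*\beta_n$.

In $\mathrm{MU}_*(R/\eta)$, the Hurewicz image of $\rho_{2k}$ has the coordinates $\pm u_{2k}$ and $\pm u_{2k-1}$ on the two cells of $C\eta$. Hence, in $\mathrm{MU}_*\mathrm{MU}$, each $u_n$ is congruent modulo decomposables to $\pm$ the Hurewicz image of $\rho_n$.

The ring $\mathrm{MU}_*R$ is polynomial over $\mathbb Z$. Consider two integer-valued functionals on its indecomposables of degree $2n$:

- the map $\mathrm{MU}_*R\to\mathrm{MU}_*\mathrm{MU}\to\mathrm{MU}_*$ given by multiplication, followed by $s_n/m_n$;
- the map $\mathrm{MU}_*R\to H_*R\cong H_*B\mathrm{SU}$, followed by evaluation of $s_n/m_{n-1}$.

The second is integral because $s_n\equiv c_1^n\pmod p$ when $n$ is a power of $p$. On $u_n$ they take the values $\pm m_{n-1}$ and $\pm m_n$, which are coprime. So the $u_n$ belong to a system of polynomial generators.

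The Pontryagin ring $(\mathrm{MU}\otimes R)_*(\Omega V)$ is the quotient $\mathrm{MU}_*R[\beta_5,\beta_6,\dots]$ of the commutative ring $(\mathrm{MU}\otimes R)_*(\Omega \mathrm{SU})$. We have $T=R\otimes_{R[\Omega V]}R$, where one module structure is trivial and the other is given by $\Omega\xi$. On $\mathrm{MU}_*R$, the class $\beta_n$ acts by 0 in the first structure and by $u_n$ in the second. The $E_2$-term of the Künneth spectral sequence for $\mathrm{MU}_*T$ is therefore the Koszul homology of the regular sequence $(u_n)$. It is $\mathrm{MU}_*R/(u_5,u_6,\dots)$, concentrated in filtration zero. □

**Proposition 5.4.**

1. *$\pi_*(T/\eta)=W_*/\mathfrak a=\mathbb Z[\rho_1,\rho_3,\rho_4]$.*
2. *$\mathcal H_*(R)\to\mathcal H_*(T)$ is onto, and $\mathcal H_*(T)$ is spanned by the monomials in $\rho_1^2$ and $\omega_2$.*
3. *$\pi_*R\to\pi_*T$ is onto.*
4. *The spectra $T$ and $\mathrm{KO}\otimes T$ are of real type.*

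*Proof.* (1) By Lemma 3.3 and Proposition 5.3, $\pi_*(T/\eta)$ is a torsion-free quotient of $W_*$. Giving $t$ degree 2, the Poincaré series of $\pi_*T\otimes\mathbb Q$ is
$$1/(1-t^2)(1-t^3)(1-t^4).\tag{5.5}$$
So $\pi_*(T/\eta)$ has the same ranks as $W_*/\mathfrak a$, and it suffices to show that $\mathfrak a\otimes\mathbb Q$ maps to zero.

This ideal is generated by the cycles $\rho_{2k-1}$ and $2\rho_{2k}-\rho_1\rho_{2k-1}$ for $k\geq3$, which lie in $R_*\otimes\mathbb Q$. They die in $\pi_*T\otimes\mathbb Q$ because $\iota f$ is null. Their multiples then die as well, by the pairing $W_*\otimes\pi_*T\to\pi_*(T/\eta)$.

(2) By Fact 3.1(2), $W_*=\mathbb Z[\rho_1,\rho_3,\rho_4]\oplus\mathfrak a$ is a splitting of complexes, and $\omega_k\in\mathfrak a$ for $k\ge3$.

(3) Surjectivity in odd degrees follows from (2) and the right-hand map in Lemma 3.4. Let $z\in\pi_*T$ have even degree. Then $\eta z=\eta\,\iota(z')$ for some $z'\in R_*$. So $z-\iota(z')=\delta w$ with $w\in\pi_*(T/\eta)$, and $w$ lifts to $W_*$ by (1).

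(4) For $T$ this follows from (1) and (3). By Lemma 3.7, $\pi_*(\mathrm{KO}\otimes T/\eta)$ is even and torsion-free, and $\pi_*(\mathrm{KO}\otimes T)$ is a quotient of $\pi_*(\mathrm{KO}\otimes R)$. The latter vanishes in degrees $3,5,7$ modulo 8 by Lemma 3.6(1). □

## 6. The identification with tjF

**Lemma 6.1.** *The map $\sigma^\sharp$ extends to an $R$-module map $T\to L$.*

*Proof.* Put $L_{\mathbb Q}=(\mathrm{tmf}_{\mathbb Q})^{tS^1}$, and let $Y_0$ be as in Fact 2.4(4). We have $L/\eta\otimes Y_0=(\mathrm{tmf}\otimes Y_0/\eta)^{tS^1}$. Its Tate spectral sequence is even and torsion-free, so its homotopy injects into that of $L_{\mathbb Q}/\eta\otimes Y_0$. By Lemma 3.3, $\pi_*(L/\eta)$ injects into $\pi_*(L_{\mathbb Q}/\eta)$. Hence $\widetilde L^0(P)$ injects into $\widetilde L_{\mathbb Q}^0(P)$.

The class $f$ vanishes in the latter group, since $L_{\mathbb Q}$ is rational and the classical elliptic genus vanishes on flops. Now apply Lemma 5.2. □

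The obstruction to lifting $T\to L\to\bar L$ to tjF lies in $\mathrm{tmf}^2(T)$. To control this group we need the following lemma.

**Lemma 6.2.** *Let $\mathcal O$ be one of $\mathcal O_1,\mathcal O_2,\mathcal O_{12}$. For all $j\in\mathbb Z$, the group $\pi_{8j+5}(\mathcal O\otimes T)$ is zero and $\pi_{8j+4}(\mathcal O\otimes T)$ is torsion-free.*

*Proof.* By flatness, $\mathrm{MU}_*(\mathcal O\otimes T)=\mathrm{MU}_*\mathcal O\otimes_{\mathrm{MU}_*}\mathrm{MU}_*T$ is even and torsion-free. By Lemma 3.3, so is $\pi_*(\mathcal O\otimes T/\eta)$. Thus the torsion of $\pi_*(\mathcal O\otimes T)$, which includes its odd part, is killed by 2. It therefore suffices to prove $\pi_{8j+5}N=0$ for $N=\mathcal O\otimes T/2$. Note that $\pi_*(N/\eta)$ is even.

The Adams self-map $v_1^4$ of the Moore spectrum gives a cofiber sequence of $R$-modules
$$N\to N[v_1^{-1}]\to N/v_1^\infty .$$
The spectrum $\mathcal O$ is a filtered colimit of shifts of tmf by multiples of 8. By Fact 2.4(3), $N[v_1^{-1}]$ is a filtered colimit of sums of such shifts of $\mathrm{KO}\otimes T/2$. Since $\mathrm{KO}\otimes T$ is of real type, $\pi_{8j+5}N[v_1^{-1}]=0$. It remains to show that $\pi_{8j+6}N[v_1^{-1}]\to\pi_{8j+6}(N/v_1^\infty)$ is onto.

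The spectrum $N/(v_1^4,\tilde x_3)$ is $E(2)$-local, and it is acyclic for $K(0)$ and $K(1)$. It is also $K(2)$-acyclic, because $\tilde x_3$ is a unit in $K(2)_*R$ by (3.2). So it is zero, and $\tilde x_3$ acts invertibly on $N/v_1^\infty$.

As $\eta\tilde x_3=0$, it follows that $\eta$ acts trivially on $\pi_*(N/v_1^\infty)$. Every class of degree $8j+6$ is therefore $\delta w$ for some $w\in\pi_{8j+8}\big((N/v_1^\infty)/\eta\big)$. Since $\pi_{8j+7}(N/\eta)=0$, the class $w$ lifts to $N[v_1^{-1}]/\eta$. Applying $\delta$ to this lift proves the claim. □

**Proposition 6.3.** *A map $T\to\Sigma^2\mathrm{tmf}$ that is zero on rational homotopy is null.*

*Proof.* Since $T$ is connective, $\mathrm{tmf}^2(T)=\mathrm{Tmf}^2(T)$. Anderson duality gives an exact sequence
$$0\to\mathrm{Ext}\big(\pi_{-20}(\mathrm{Tmf}\otimes T),\mathbb Z\big)\to\mathrm{Tmf}^2(T)\to\mathrm{Hom}\big(\pi_{-19}(\mathrm{Tmf}\otimes T),\mathbb Z\big)\to0 .$$
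The right-hand group is detected rationally, so it suffices to show $\pi_{-20}(\mathrm{Tmf}\otimes T)=0$.

Consider the Mayer–Vietoris sequence
$$\pi_{-19}(\mathcal O_{12}\otimes T)\to\pi_{-20}(\mathrm{Tmf}\otimes T)\to\pi_{-20}(\mathcal O_1\otimes T)\oplus\pi_{-20}(\mathcal O_2\otimes T).$$
By Lemma 6.2, the middle group is torsion-free. It is also rationally zero. Indeed, $\pi_*T\otimes\mathbb Q$ is even and lies in nonnegative degrees, and the even part of $\pi_*\mathrm{Tmf}\otimes\mathbb Q$ lies in nonnegative degrees. □

*Proof of Theorem 1.1.* Consider the composite
$$T\to L\to\bar L\xrightarrow{\mathrm{res}}\Sigma^2\mathrm{tmf}.$$
Its restriction to $R$ is rationally zero by Fact 2.3. Since $\pi_*R\to\pi_*T$ is onto, the composite is rationally zero, and so it is null by Proposition 6.3. We obtain a lift
$$g\colon T\to\mathrm{tjF}.$$
The maps $g\iota$ and jac agree rationally, because they do so in $\bar L$. By Lemma 3.6(2), they are homotopic.

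By Fact 2.2, $g$ is onto in homotopy. By (5.5), its source and target have the same ranks, so its kernel is torsion. The kernel therefore lies in degrees $8j+1$ and $8j+2$.

By Lemma 3.4 and Proposition 5.4(2), the dimension of $\pi_{8j+1}T$ over $\mathbb F_2$ is at most the number of monomials of degree $8j$ in $\rho_1^4$ and $\omega_2$. These two classes have degrees 8 and 16, so by Fact 2.1 this number is the dimension of $\pi_{8j+1}\mathrm{tjF}$. Thus $g$ is bijective in degree $8j+1$. The torsion of $\pi_{8j+2}T$ is $\eta\,\pi_{8j+1}T$, and $\eta$ is injective on $\pi_{8j+1}\mathrm{tjF}$. Hence $g$ is also injective in degree $8j+2$, and it is an equivalence. □

*Proof of Corollary 1.2.* If $\varphi\circ\mathrm{flop}$ is null, then so is $\varphi\circ f$, and Lemma 5.2 applies. The converse follows from Proposition 4.2. □

## 7. The Conner–Floyd theorem

Let $K$ be the fiber of $\iota\colon R\to T$. By Section 5, its homotopy and that of $K/\eta$ are
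$$\pi_*K=J:=\ker(\mathrm{jac}\colon R_*\to\pi_*\mathrm{tjF}),\qquad \pi_*(K/\eta)=\mathfrak a .$$
So $K$ is of real type, and so is $\mathrm{KO}\otimes K$, by the argument for Proposition 5.4(4). Since $\pi_{8j}\mathrm{tjF}$ is torsion-free, $J_{8j}$ consists of the classes in $R_{8j}$ with vanishing classical elliptic genus. Set
$$G=(R\otimes P)\ \oplus\ \bigoplus_{j}\ \bigoplus_{y\in J_{8j}}\Sigma^{8j}R .$$
The map $G\to R$ given by $f$ and the classes $y$ lifts to an $R$-module map $G\to K$. The image of $G_*(X)$ in $R_*(X)$ is contained in $I'_*(X)$.

**Lemma 7.1.** *The maps $R\to T$ and $G\to K$ are onto on $\mathrm{MU}_*$, on $\pi_*(-/\eta)$, and on $\pi_*$.*

*Proof.* For $R\to T$ this was shown in Section 5. For $G\to K$, the first claim is Proposition 5.3, and the second follows by Lemma 3.3. On $\pi_{8j}$ the map is onto by construction, and $\pi_{8j+1}K=\eta\,\pi_{8j}K$. Every other class in $\pi_*K$ is killed by $\eta$. It therefore lies in the image of $\delta$, and lifts by the second claim. □

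**Proposition 7.2.** *For every spectrum $X$, the maps $R_*(X)\to T_*(X)$ and $G_*(X)\to K_*(X)$ are onto after inverting $\Delta$.*

*Proof.* It suffices to prove this after localizing at a homogeneous prime $\mathfrak p\subset R_*$ with $\Delta\notin\mathfrak p$. If $J\not\subset\mathfrak p$, then $T_{\mathfrak p}=0$ and $G_{\mathfrak p}\to K_{\mathfrak p}=R_{\mathfrak p}$ has a section, by Lemma 7.1. So assume $J\subset\mathfrak p$.

*Case 1: $2\notin\mathfrak p$ or $\tilde x_3\notin\mathfrak p$.* Then $\eta=0$ in $R_{\mathfrak p}$, so every $R_{\mathfrak p}$-module $N$ is a natural retract of $N/\eta$. By Lemma 3.3, it suffices to prove surjectivity after tensoring with MU.

By Theorem 1.1 and Proposition 5.3, the quotient ring $\mathrm{MU}_*T$ of $\mathrm{MU}_*R$ is the subring $\mathrm{MU}_*\mathrm{tjF}$ of $\mathrm{MU}_*\mathrm{TJF}$. Hence $\mathrm{MU}_*T[\Delta^{-1}]=\mathrm{MU}_*\mathrm{TJF}$. This is free over $\mathrm{MU}_*\mathrm{TMF}$, and so flat over $\mathrm{MU}_*$. Therefore $\mathrm{MU}_*T_{\mathfrak p}$ is flat, and so is the kernel $\mathrm{MU}_*K_{\mathfrak p}$ of the surjection from $\mathrm{MU}_*R_{\mathfrak p}$. For $N=T_{\mathfrak p}$ and $N=K_{\mathfrak p}$ we get
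$$\mathrm{MU}_*(N\otimes X)=\mathrm{MU}_*N\otimes_{\mathrm{MU}_*}\mathrm{MU}_*X,$$
and surjectivity follows from Lemma 7.1.

*Case 2: $2,\tilde x_3\in\mathfrak p$.* By Fact 2.1(2), $\tilde x_4\notin\mathfrak p$.

We claim that $(R_*\mathrm{KO})_{\mathfrak p}$ is faithfully flat over $(R_*)_{\mathfrak p}$. It is flat by Lemma 3.7. If it is not faithfully flat, then finitely many homogeneous elements $r_1,\dots,r_s\in\mathfrak p$ generate its unit ideal, and we may take $r_1=2$. Put
$$N=T_{\mathfrak p}\otimes_RR/r_1\otimes_R\dots\otimes_RR/r_s .$$
The ring $\pi_*T=R_*/J$ is Noetherian, and $\pi_*T_{\mathfrak p}\ne0$. So $N\ne0$, by $s$ applications of Nakayama's lemma.

On the other hand, each $r_i$ acts nilpotently on $\mathrm{KO}_*N$, so $\mathrm{KO}\otimes N=0$. On $\mathrm{MU}_*N$, the element 2 acts nilpotently and $\tilde x_4$ acts invertibly. By (3.2), $v_1$ acts invertibly. The spectra $v_1^{-1}\mathrm{MU}_{(2)}$ and $\mathrm{KO}_{(2)}$ have the same Bousfield class [Rav84], so $\mathrm{MU}\otimes N=0$. By Lemma 3.3, $N/\eta=0$ and hence $N=0$. This contradiction proves the claim.

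By Lemmas 7.1 and 3.7, the maps $\mathrm{KO}\otimes R\to\mathrm{KO}\otimes T$ and $\mathrm{KO}\otimes G\to\mathrm{KO}\otimes K$ satisfy the hypotheses of Lemma 3.8. They are therefore onto on the homology of $X$. By Lemma 3.7, this says that the cokernels of the two maps in the proposition vanish after tensoring with $R_*\mathrm{KO}$. By the claim, they vanish at $\mathfrak p$. □

*Proof of Theorem 1.3.* By Proposition 7.2, the sequence
$$G_*(X)[\Delta^{-1}]\to R_*(X)[\Delta^{-1}]\to T_*(X)[\Delta^{-1}]\to0$$
is exact. The map $\mathrm{Jac}\colon R_*(X)[\Delta^{-1}]\to\mathrm{TJF}_*(X)$ kills $I_*(X)$ by Proposition 4.2. It kills $J\cdot R_*(X)$ because it is multiplicative. So it induces a natural transformation of homology theories
$$T_*(X)[\Delta^{-1}]\to\mathrm{TJF}_*(X).$$
For $X=S^0$ this is the isomorphism $(R_*/J)[\Delta^{-1}]\cong\pi_*\mathrm{TJF}$. Hence it is an isomorphism for all $X$.

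It follows that, after inverting $\Delta$, the map Jac is onto and the inclusions
$$\operatorname{im}G_*(X)\ \subset\ I'_*(X)\ \subset\ I_*(X)+J\cdot R_*(X)\ \subset\ \ker\mathrm{Jac}$$
are equalities. This proves both statements. □

## 8. The necessity of the modifications

The class $\eta\Delta=\eta x_4x_8$ is nonzero in $\pi_*\mathrm{tjF}$. By Lemma 3.4, $\Delta$ therefore has nonzero image in $\mathcal H_*(T)$ and in $\mathcal H_*(R)$.

**Proposition 8.1.**

1. *The map $R_*(X)\otimes_{R_*}\pi_*\mathrm{TJF}\to\mathrm{TJF}_*(X)$ is not injective for $X=\mathbb{CP}^2$.*
2. *The map $(R_*(X)/I_*(X))[\Delta^{-1}]\to\mathrm{TJF}_*(X)$ is not injective for $X$ a point.*
3. *The $R$-module $T$ is not equivalent under $R$ to a quotient $R/(y_1,y_2,\dots)$ by elements $y_i\in R_*$.*

*Proof.* (1) We may replace $\mathbb{CP}^2$ by $C\eta$. The flop class $\rho_6$ dies in $\pi_*(\mathrm{TJF}/\eta)$. We show that it is nonzero in $(W_*/JW_*)[\Delta^{-1}]$. Define a ring map
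$$\phi\colon W_*\to\mathbb F_2[\rho_1,\rho_4,\epsilon]/\epsilon^2$$
by fixing $\rho_1$ and $\rho_4$, sending $\rho_6$ to $\epsilon$, and sending the other generators to 0.

The image of $J$ in $W_*$ consists of cycles in $\mathfrak a$. Modulo $(2,\rho_3,\rho_7,\rho_8,\dots)$, the operator $\partial$ preserves the total degree in $\rho_5$ and $\rho_6$. For $\alpha,\beta\in\mathbb F_2[\rho_1,\rho_4]$ it sends $\alpha\rho_5+\beta\rho_6$ to $\beta\rho_5$. So the linear part of a cycle has $\beta=0$, and $\phi(J)=0$.

Modulo $\epsilon$, the map $\phi$ embeds $\mathcal H_*(T)$ in $\mathbb F_2[\rho_1,\rho_4]$, as it sends $\omega_2$ to $\rho_4^2$. Thus $\phi(\Delta)\ne0$ modulo $\epsilon$, and $\phi(\Delta^n\rho_6)\ne0$ for all $n$.

(2) Under the isomorphism $\pi_{25}R\cong\mathcal H_{24}(R)$ of Lemma 3.4, the class $\omega_3$ corresponds to an element $t\in J$. Since $\mathcal H_*(R)$ is a domain, $\Delta^nt\ne0$ for all $n$. None of these classes is a flop, because $\pi_{8j+1}F=0$ by Lemma 3.6(1).

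(3) The $\hat A$-genus of an SU-manifold is a specialization of its elliptic genus. So by Lemma 3.6(2), the $E_\infty$-orientation $R\to\mathrm{ko}$ is flop invariant. By Corollary 1.2, it kills $J$, and $\mathrm{ko}\otimes_RT\simeq\mathrm{ko}\otimes V_+$. This ko-module is not free, since $\mathrm{Sq}^2$ is nonzero on $H^{11}(V;\mathbb F_2)$. But if $T\simeq R/(y_1,y_2,\dots)$, then all $y_i$ lie in $J$, and $\mathrm{ko}\otimes_RT$ is free. □

*Remark 8.2.* Theorem 1.3 also fails if $\Delta$ is not inverted. For $X=H\mathbb F_2$, the group $\mathrm{tjF}_*(X)$ has classes of odd degree, whereas $R_*(X)$ is even. ⌟
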